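# Sharp eigenvalue ratios under nonnegative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact weighted manifold with nonnegative Bakry–Émery Ricci curvature, and for the Neumann Laplacian of a convex domain, we prove in every dimension that
$$\lambda_k\le k^2\lambda_1,\qquad \lambda_{k+1}\le 4\lambda_k,\qquad \lambda_k\le C(k/l)^2\lambda_l\quad(k\ge l\ge1),$$
with $C$ universal. The first two inequalities are sharp. The first was conjectured for convex domains and known there for $k\le3$. The second proves a conjecture of Funano in the Riemannian setting. We also answer the question of Gozlan and Herry on the converse to multiple-set concentration, with the optimal dependence on the number of sets.

## 1. Introduction

Let $M$ be a compact connected smooth Riemannian manifold whose boundary is empty or convex (nonnegative second fundamental form). Let $\mu=e^{-V}\mathrm{vol}$ be a probability measure with $V$ smooth, and put $L=\Delta-\nabla V\cdot\nabla$. The eigenvalues of $-L$, with Neumann conditions and counted with multiplicity, are $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. The condition $CD(-K,\infty)$ means $\mathrm{Ric}+\nabla^2V\ge -K$.

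### Previous results

Under $CD(0,\infty)$, Funano and Shioya [FS] proved $\lambda_k\le C_k\lambda_1$ with $C_k$ independent of the dimension. Funano [F1] obtained $C_k=C^k$, and Liu [L] obtained $C_k=641k^2$. For Euclidean convex domains, the sharp inequality $\lambda_k\le k^2\lambda_1$ is conjectured in [AIM, Conjecture 3.2]. Tang and Zhang [TZ] recently proved it for $k=2,3$, leaving $k\ge4$ open.

Funano [F1] conjectured that $\lambda_{k+1}\le C\lambda_k$ under $CD(0,\infty)$, with $C$ universal. This was known for homogeneous manifolds (see [F1]). Bonifacio and Hinterbichler [BH] obtained the constant $4$ on closed Einstein manifolds of nonnegative scalar curvature, under an additional sign condition on the Lichnerowicz Laplacian. For convex domains in $\mathbb R^n$, Funano proved $\lambda_{k+1}\le Cn^4\lambda_k$ in [F2] and $\lambda_k\le Cn^{10}(k/l)^2\lambda_l$ in [F3].

### New results

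**Theorem 1.** *Under $CD(0,\infty)$, $\lambda_k\le k^2\lambda_1$ for every $k\ge1$.*

**Theorem 2.** *Under $CD(0,\infty)$, $\lambda_{k+1}\le4\lambda_k$ for every $k\ge1$. More generally, under $CD(-K,\infty)$ with $K\ge0$,*
$$\lambda_{k+1}\le4\lambda_k+\tfrac32K.$$

**Theorem 3.** *Under $CD(0,\infty)$, $\lambda_k\le C(k/l)^2\lambda_l$ for all $k\ge l\ge1$. One may take $C=5\cdot10^9$.*

All three theorems hold for the Neumann Laplacian of any bounded convex domain in $\mathbb R^n$. Indeed, such a domain is a Hausdorff limit of smooth convex domains, and the Neumann eigenvalues converge (see [TZ, §4]).

An interval, or a sufficiently thin box in any dimension, has $\lambda_i=i^2\lambda_1$ for $i\le k$. So the constants $k^2$ and $4$ are optimal, as is the exponent in Theorem 3. The constant in Theorem 3 is not optimized. Funano states his conjecture also for singular Alexandrov spaces, which we do not treat.

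Gozlan and Herry [GH] discussed an approach to Funano's conjecture through concentration of measure. Write $A_r$ for the open $r$-neighbourhood of $A$. Say that $MC_k(a)$ holds if, whenever Borel sets $A_1,\dots,A_k$ with union $A$ satisfy $\mu(A_i)\ge1-\mu(A)$ for all $i$, we have
$$1-\mu(A_r)\le(1-\mu(A))\,e^{-\min(ar^2,\sqrt a\,r)}\qquad\text{for }0<r\le\tfrac12\min_{i\ne j}d(A_i,A_j).$$
They proved $MC_k(c\lambda_k)$. They asked whether, under $CD(0,\infty)$, $MC_k(a)$ conversely implies $\lambda_k\ge\varphi_k(a)$ for a universal function $\varphi_k$.

**Theorem 4.** *Let $M$ be a complete manifold, or a smooth geodesically convex domain in one, satisfying $CD(0,\infty)$. For $k\ge2$, $MC_k(a)$ implies $\lambda_k\ge\lambda_1\ge ca/k^4$. For every $k\ge2$ there is an example satisfying $MC_k(a)$ with $\lambda_k\le Ca/k^4$. Here $c,C>0$ are universal.*

So the answer is yes, but there is no converse uniform in $k$. Our proofs of Theorems 1–3 do not use concentration.

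## 2. The curvature input

Integrals are with respect to $\mu$ unless another measure is shown. In Theorems 1–3, curvature enters only through the following standard lemma.

**Lemma 5.** *Assume $CD(-K,\infty)$. Let $Lu=-\lambda u$ with Neumann conditions, and put $v=|\nabla u|$. For every Lipschitz $\psi\ge0$,*
$$\int\nabla v\cdot\nabla\psi\le(\lambda+K)\int v\psi .$$

*Proof.* Put $v_\delta=\sqrt{v^2+\delta}$. Bochner's formula and $|\nabla v_\delta|\le|\nabla^2u|$ give
$$v_\delta Lv_\delta=\tfrac12L(v^2)-|\nabla v_\delta|^2\ge-(\lambda+K)v^2.$$
On the boundary, the outward derivative of $v^2$ is $-2\,\mathrm{II}(\nabla u,\nabla u)\le0$. Hence $\int\nabla v_\delta\cdot\nabla\psi\le(\lambda+K)\int\psi v^2/v_\delta$. Let $\delta\to0$. ∎

## 3. Proof of Theorem 2

We use the first three moments of the spectral measure of the square of an eigenfunction. Sum rules for this measure appear in [BH], and the case $\psi=v^3$ of Lemma 5 is used in [TZ].

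Rescale the metric so that $\lambda_k=1$. Let $Lu=-u$ with $u\ne0$, and put $v=|\nabla u|$. The function $u^2$ lies in the domain of the self-adjoint operator $Y=\mathrm{Id}+L/2$, and $Y(u^2)=v^2\in H^1$. So the spectral measure $\nu$ of $Y$ at $u^2$ has moments
$$M_0=\int u^4,\quad M_1=\int u^2v^2,\quad M_2=\int v^4,\quad M_3=\int v^4-2\int v^2|\nabla v|^2 .$$
Testing $Lu=-u$ against $u^3$ gives $M_0=3M_1$. Lemma 5 with $\psi=v^3$ gives $3M_3\ge(1-2K)M_2$. Therefore
$$0\le3M_3-(1-2K)M_2+(1+K)(M_0-3M_1)=\int(y-1)Q(y)\,d\nu(y),$$
where $Q(y)=3y^2+(1+K)(2y-1)$.

Clearly $Q>0$ for $y\ge\frac12$. Also $Q>0$ for $y<-1-\frac34K$, because $Q$ is decreasing there and $Q(-1-\frac34K)=\frac3{16}K^2$.

The measure $\nu$ is carried by the points $1-\lambda_i/2\le1$. Suppose no $\lambda_i$ lies in $(1,4+\frac32K]$. Then $(y-1)Q(y)<0$ at all these points except $y=1$. So $\nu$ is concentrated at $1$, and $u^2$ is constant. This is impossible, since $u$ changes sign. Thus some eigenvalue lies in $(1,4+\frac32K]$, and it is at least $\lambda_{k+1}$. ∎

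## 4. Proof of Theorem 1

Fix $k\ge2$, rescale so that $\lambda_1=1$, and put
$$\Lambda=k^2,\qquad p=\Lambda/2 .$$
Let $u$ be a first eigenfunction and $v=|\nabla u|$. Define $r\ge0$ and, where $r>0$, an angle $\theta\in[0,\pi]$ by
$$u=-r\cos\theta,\qquad v=r\sin\theta .$$
The function $r^2$ is the classical auxiliary function of gradient estimates. Our test functions are $r^ph(\theta)$. This leads to a Sturm–Liouville problem for $h$, whose zeros we count with a corrected Prüfer angle. The use of Prüfer angles is inspired by the one-dimensional ratio bounds of Ashbaugh and Benguria [AB].

Primes denote derivatives in $\theta$. Set
$$s=\sin\theta,\qquad\sigma=\sin\theta\cos\theta,\qquad E=\Lambda s^2-1,\qquad U=p^2s^4-\Lambda\sigma^2 .$$
The exponent $p=k^2/2$ is chosen so that the following identity holds:
$$
\begin{aligned}
B(x,y)&:=\frac{E^2}{2\Lambda}(\Lambda x^2+y^2)-E\sigma xy+\Big(\frac E2-U\Big)x^2\\
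&\;=\frac{(Ey-\Lambda\sigma x)^2}{2\Lambda}+\frac{\Lambda(\Lambda-2)}4s^4x^2\ \ge\ 0 .
\end{aligned}\tag{1}
$$

### Step 1. Two integral relations

Let $d\omega=r^\Lambda d\mu$. Almost everywhere on $\{v=0\}$ we have $\nabla^2u=0$, hence $u=0$. So $\omega(v=0)=0$. On $\{v>0\}$ define
$$\mathbf n=\frac{\nabla u}v,\qquad Z=\frac{\nabla v+u\mathbf n}v .$$
Differentiating $r$ and $\theta$ gives
$$\nabla\log r=s^2Z,\qquad\nabla\theta=\mathbf n+\sigma Z.\tag{2}$$
If $h$ is Lipschitz on $[0,\pi]$ and $a\ge1$, then $r^ah(\theta)$, extended by zero where $r=0$, is Lipschitz on $M$. The product $h'\nabla\theta$ is defined almost everywhere, since $\nabla\theta=0$ almost everywhere on the preimage of a null set.

For a function $H$ of $\theta$, put $X_H=H'\nabla\theta+EHZ$. We claim that
$$\int\mathbf n\cdot X_H\,d\omega=0\qquad\text{if $H/s$ is Lipschitz on }[0,\pi],\tag{3}$$
$$\int Z\cdot X_H\,d\omega\le0\qquad\text{if $H/s^2$ is Lipschitz and nonnegative}.\tag{4}$$
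Indeed, $\psi=r^\Lambda H/v$ is Lipschitz, and (2) gives $\nabla\psi=r^\Lambda v^{-1}(X_H-H\cot\theta\,\mathbf n)$. Since $\nabla v/v=Z+\cot\theta\,\mathbf n$, we obtain
$$\nabla u\cdot\nabla\psi-u\psi=r^\Lambda\,\mathbf n\cdot X_H,$$
$$\nabla v\cdot\nabla\psi-v\psi=r^\Lambda\big(Z\cdot X_H+\mathbf n\cdot X_{H\cot\theta}\big).$$
The first identity gives (3). The second gives (4), by Lemma 5 and by (3) applied to $H\cot\theta$. All terms are integrable because $|Z|\le C/(rs)$ and $\Lambda\ge4$.

### Step 2. Reduction to one variable

To avoid degenerate coefficients, fix $\varepsilon>0$. Adjoin to $(M,\omega)$ a disjoint copy of $(0,\pi)$ with coordinate $\theta$, measure $\varepsilon\,d\theta$, and vector fields $\mathbf n=\partial_\theta$, $Z=0$. Call the resulting measure $\omega_\varepsilon$. Relations (3) and (4) hold for $\omega_\varepsilon$, since $H(0)=H(\pi)=0$. Put
$$W(h)=|h'\nabla\theta+ps^2hZ|^2-\Lambda h^2,\qquad\mathcal Q_\varepsilon(h)=\int W(h)\,d\omega_\varepsilon .$$
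By (2),
$$\mathcal Q_\varepsilon(h)=\int_M\big(|\nabla(r^ph)|^2-\Lambda(r^ph)^2\big)\,d\mu+\varepsilon\int_0^\pi(h'^2-\Lambda h^2)\,d\theta.\tag{5}$$
We will find a $(k+1)$-dimensional space on which $\mathcal Q_\varepsilon\le0$.

Let $m_0,m_1,m_2$ be the images under $\theta$ of $\omega_\varepsilon$, $(\mathbf n\cdot Z)\omega_\varepsilon$ and $|Z|^2\omega_\varepsilon$. They are locally finite measures on $(0,\pi)$. With $D$ the distributional derivative, (3) and (4) say that
$$D(m_0+\sigma m_1)=Em_1,\qquad D(m_1+\sigma m_2)=Em_2+\kappa$$
for a measure $\kappa\ge0$. Hence
$$m_0+\sigma m_1=j\,d\theta,\qquad m_1+\sigma m_2=f\,d\theta,$$
where $j$ and $f$ have locally bounded variation. We take them right-continuous.

The function $q=j+\sigma f$ is the density of the image of $|\nabla\theta|^2\omega_\varepsilon$, so $q\ge\varepsilon$. The measure $\tau=m_2-(f^2/q)\,d\theta$ is nonnegative, being the image of $|Z-(f/q)\nabla\theta|^2\omega_\varepsilon$. In these terms,
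$$m_0=\frac{j^2}q\,d\theta+\sigma^2\tau,\tag{6}$$
$$Dj=\frac{Ef}q\,j\,d\theta-E\sigma\,\tau,\qquad Df=\frac{Ef}q\,f\,d\theta+E\tau+\kappa.\tag{7}$$

Let $\alpha=\arcsin(1/k)$, $\beta=\pi-\alpha$ and $I=(\alpha,\beta)$. Then $E>0$ on $I$, $E(\alpha)=E(\beta)=0$, and $k\alpha\le\pi/3$.

### Step 3. Bounds on the coefficients

**Lemma 6.** *On $I$ we have $0<q\le2j$ and $j\ge c_0$, where $c_0>0$ does not depend on $\varepsilon$.*

*Proof.* Let $w_\pm=2j\pm f$. By (7),
$$Dw_\pm=\frac{Ef}q\,w_\pm\,d\theta\pm\big(E(1\mp2\sigma)\tau+\kappa\big).$$
Recall that $|\sigma|\le\frac12$. After multiplication by $\exp(-\int Ef/q\,d\theta)$, the function $w_+$ is therefore nondecreasing on $I$, and $w_-$ is nonincreasing. Now $w_+=2q>0$ at $\pi/4$, and $w_-=2q>0$ at $3\pi/4$. In particular,
$$f<2j\ \text{ on }(\alpha,\tfrac\pi2],\qquad -f<2j\ \text{ on }[\tfrac\pi2,\beta).\tag{8}$$
If $\sigma f\le0$, then $0<q\le j$. If $\sigma f>0$, then (8) gives $\sigma f\le|f|/2<j$. In both cases $0<q\le2j$.

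Next, $Dj=E(f\,d\theta-\sigma m_2)$. So $j$ is continuous at $\pi/2$. By (8), $Dj\le2\Lambda j\,d\theta$ on the left half of $I$, and $Dj\ge-2\Lambda j\,d\theta$ on the right half. Hence
$$j\ge e^{-\pi\Lambda}j(\pi/2)=e^{-\pi\Lambda}q(\pi/2)\quad\text{on }I.$$
Apply Hopf's lemma to a small ball in $\{u>0\}$ that touches $\{u=0\}$ in the interior of $M$. It gives a point where $u=0$ and $\nabla u\ne0$. At that point $\theta=\pi/2$ and $|\nabla\theta|=1$. The coarea formula near this point bounds $q(\pi/2)$ below independently of $\varepsilon$. ∎

### Step 4. The end intervals

**Lemma 7.** *Let $\gamma(\theta)=\cos k\theta$. Then*
$$\int_{\{\theta\le\alpha\}}W(\gamma)\,d\omega_\varepsilon\le\big(\gamma\gamma'j+\tfrac12\gamma^2f\big)(\alpha+),$$
$$\int_{\{\theta\ge\beta\}}W(\gamma)\,d\omega_\varepsilon\le-\big(\gamma\gamma'j+\tfrac12\gamma^2f\big)(\beta-).$$

*Proof.* Put
$$H_1=\gamma\gamma',\qquad H_2=\tfrac12(E+\gamma^2)=\tfrac12(k^2\sin^2\theta-\sin^2k\theta)\ge0 .$$
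These are admissible in (3) and (4) respectively. Their derivatives are $H_1'=\gamma'^2-\Lambda\gamma^2$ and $H_2'=\Lambda\sigma+\gamma\gamma'$.

Expand $\mathbf n\cdot X_{H_1}+Z\cdot X_{H_2}-W(\gamma)$, using $\nabla\theta=\mathbf n+\sigma Z$ and $\gamma'^2+\Lambda\gamma^2=\Lambda$. The terms without $Z$ cancel. The coefficient of $\mathbf n\cdot Z$ is $\sigma(\Lambda-\Lambda\gamma^2-\gamma'^2)=0$. The coefficient of $|Z|^2$ is
$$\sigma H_2'+EH_2-(\sigma\gamma'+ps^2\gamma)^2=B(\gamma,\gamma')\ge0.$$
Thus $W(\gamma)\le\mathbf n\cdot X_{H_1}+Z\cdot X_{H_2}$.

For a Lipschitz function $\chi(\theta)\ge0$, apply (3) to $\chi H_1$ and (4) to $\chi H_2$. This gives
$$\int\chi W(\gamma)\,d\omega_\varepsilon\le-\int_0^\pi\chi'(H_1j+H_2f)\,d\theta .$$
Let $\chi$ decrease, through piecewise linear cutoffs, to the indicator of $[0,\alpha]$ or of $[\beta,\pi]$. Since $E(\alpha)=E(\beta)=0$, the lemma follows. ∎

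### Step 5. Oscillation in the middle interval

On $I$, solve the Euler–Lagrange system of $\mathcal Q_\varepsilon$,
$$g'=\frac{F-ps^2fg}q,\qquad DF=\frac{ps^2fF-\Lambda j^2g}q\,d\theta+Ug\,\tau,\tag{9}$$
with initial data
$$g(\alpha)=\gamma(\alpha),\qquad F(\alpha+)=(\gamma'j+\tfrac12\gamma f)(\alpha+).$$
In the unknowns $g$ and $F-g\int_{(\alpha,\theta]}U\,d\tau$, this is a linear ordinary differential system with bounded coefficients. So there is a unique solution, $g$ is Lipschitz, and $F$ has bounded variation. At a zero of $g$, the function $F$ is continuous and nonzero. Hence $g$ has finitely many zeros in $[\alpha,\beta]$.

By (6) and (9), the image of $W(g)\omega_\varepsilon$ on $I$ is
$$\frac{F^2-\Lambda j^2g^2}q\,d\theta+Ug^2\tau=D(Fg).\tag{10}$$

Fill the jumps of the curve $\theta\mapsto(\theta,j,f,g,F)$ with straight segments, and parametrize it by the mass of $d\theta+\tau+\kappa$. We obtain a Lipschitz curve on which $\varepsilon\le q\le2j$ and $(g,F)\ne(0,0)$. By (7) and (9), its velocity is almost everywhere a nonnegative combination of three vector fields: the coefficients of $\kappa$, $\tau$ and $d\theta$. This holds on the segments too, because the first two fields depend only on $\theta$ and $g$, which are constant there.

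Along this curve, let $\varphi$ be the continuous argument of the nonzero planar vector
$$\big(kjg,\ \tfrac12fg-F\big),$$
starting from $\varphi(\alpha+)=k\alpha$.

**Lemma 8.** $\varphi(\beta-)\ge k\beta$.

*Proof.* Put $b=f/(2j)$ and $\varrho=q/j=1+2\sigma b\in(0,2]$. Define
$$\mathcal H=k\varphi-\Lambda\theta+E\int_0^b\frac{dt}{1+2\sigma t}.$$
We have $\mathcal H(\alpha+)=0$ and $\mathcal H(\beta-)=k\varphi(\beta-)-\Lambda\beta$. So it suffices to show that the derivative $\dot{\mathcal H}$ along each of the three vector fields is nonnegative.

By continuity we may compute where $g\ne0$. There we put
$$z=-k\tan\varphi=\frac F{jg}-b,$$
so that $k\dot\varphi=-\dot z\cos^2\varphi$ and $\cos^2\varphi=\Lambda/(\Lambda+z^2)$.

*The field of $\kappa$.* Here $\dot f=1$ and the other variables are fixed. Then $j\dot b=\frac12$ and $j\dot z=-\frac12$, so
$$j\dot{\mathcal H}=\tfrac12\cos^2\varphi+\frac E{2\varrho}\ge0 .$$

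*The field of $\tau$.* Here $(\dot j,\dot f,\dot F)=(-E\sigma,E,Ug)$, while $\theta$ and $g$ are fixed. Then $j\dot b=E\varrho/2$ and $j\dot z=U-E/2+E\sigma z$. By (1),
$$j\dot{\mathcal H}=\frac{E^2}2-\Big(U-\frac E2+E\sigma z\Big)\cos^2\varphi=B(1,z)\cos^2\varphi\ge0 .$$

*The field of $d\theta$.* Here $\dot\theta=1$, and (7) and (9) give $\dot b=0$ and $\varrho\dot z=b^2-\Lambda-z^2$. Hence $k\dot\varphi=(\Lambda-b^2\cos^2\varphi)/\varrho$. Put
$$P=\int_0^b\frac{t\,dt}{(1+2\sigma t)^2},\qquad\text{so that}\quad4\sigma^2P=\log\varrho+\frac1\varrho-1 .$$
Using $E'=2\Lambda\sigma$ and $\sigma'=\cos2\theta$, we get
$$
\begin{aligned}
\dot{\mathcal H}&=\frac{\Lambda-b^2\cos^2\varphi}\varrho-\Lambda+\Lambda\log\varrho-2EP\cos2\theta\\
&=\big(2+2(\Lambda-2)s^2\big)P-\frac{b^2\cos^2\varphi}\varrho .
\end{aligned}
$$
On $I$ we have $s^2\ge1/\Lambda$, and $\Lambda\ge4$. So the coefficient of $P$ is at least $3$. Since $\varrho\le2$,
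$$\varrho P=b^2\int_0^1\frac{1-t}{1+(\varrho-1)t}\,dt\ge(2\log2-1)\,b^2\ge\frac{b^2}3 .$$
Thus $\dot{\mathcal H}\ge0$. ∎

### Step 6. Conclusion

We have $\varphi(\alpha+)<\pi/2$ and, by Lemma 8, $\varphi(\beta-)>(k-\frac12)\pi$. The function $g$ vanishes exactly when $\varphi\in\frac\pi2+\pi\mathbb Z$, and $\varphi$ does not jump at such a point. So $g$ has at least $k$ zeros in $I$.

Extend $g$ continuously to $[0,\pi]$ by a multiple of $\gamma$ on each end interval. This is possible because $|\gamma|\ge\frac12$ there. Cut $g$ at its zeros into Lipschitz pieces. Distinct pieces are $\mathcal Q_\varepsilon$-orthogonal.

By (10), a piece between consecutive zeros in $(\alpha,\beta]$ has $\mathcal Q_\varepsilon=0$. By Lemma 7, (10) and the initial data, the first piece has $\mathcal Q_\varepsilon\le0$. There are now two cases.

* If $\varphi(\beta-)\ge(k+\frac12)\pi$, then $g$ has at least $k+1$ zeros in $(\alpha,\beta]$. We already have $k+1$ pieces with $\mathcal Q_\varepsilon\le0$.
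* Otherwise $k\beta\le\varphi(\beta-)<(k+\frac12)\pi$, so $z(\beta-)\le-k\tan k\beta=\gamma'(\beta)/\gamma(\beta)$. By Lemma 7 and (10), the last piece satisfies
$$\mathcal Q_\varepsilon\le\big(jg^2(z-\gamma'/\gamma)\big)(\beta-)\le0 .$$
Again we have $k+1$ such pieces.

So $\mathcal Q_\varepsilon\le0$ on a $(k+1)$-dimensional space $\mathcal V_\varepsilon$ of Lipschitz functions, each a multiple of $\gamma$ on each end interval.

It remains to remove $\varepsilon$. By (6) and Lemma 6, $m_0\ge\frac12c_0\,d\theta$ on $I$. So for $\varepsilon<c_0/4$, the image of $\omega$ under $\theta$ is at least $\frac14c_0\,d\theta$ on $I$. The sets $\{\theta<\alpha\}$ and $\{\theta>\beta\}$ have positive $\omega$-measure, because they contain neighbourhoods of the minimum and maximum points of $u$. Consequently
$$\int_0^\pi h^2\,d\theta\le C_0\int_M(r^ph)^2\,d\mu\qquad(h\in\mathcal V_\varepsilon),$$
with $C_0$ independent of $\varepsilon$. Thus $h\mapsto r^ph$ is injective on $\mathcal V_\varepsilon$. By (5), the Rayleigh quotient on its image is at most $\Lambda(1+C_0\varepsilon)$. The min–max principle gives $\lambda_k\le k^2(1+C_0\varepsilon)$. Let $\varepsilon\to0$. ∎

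## 5. Proof of Theorem 3

We multiply the low eigenfunctions by random plane waves in the coordinates of a normalized spectral embedding. Such embeddings are used in [LOT], and averaging over plane waves goes back to [K].

Replacing $l$ by an index $i\in\{1,\dots,l\}$ that minimizes $\lambda_i/i^2$ only strengthens the claim. After doing so and rescaling, we may assume that $\lambda_l=1$ and $\lambda_i\ge(i/l)^2$ for $i\le l$.

Let $\phi_0=1,\phi_1,\dots$ be orthonormal eigenfunctions. Put
$$\Phi=(\phi_0,\dots,\phi_l),\qquad R=|\Phi|\ge1,\qquad w=|d\Phi|,\qquad S=\int w^2=\sum_{i\le l}\lambda_i,$$
where norms of differentials are Hilbert–Schmidt norms. Then
$$\int R^2=l+1\le3S,\qquad\int|L\Phi|^2\le S,\qquad\int|\nabla w|^2\le S.\tag{11}$$
For the last bound, use $|\nabla w|^2\le\sum_i\big|\nabla|\nabla\phi_i|\big|^2$ and Lemma 5 with $\psi=|\nabla\phi_i|$.

**Step 1. Mass and energy overlap.** Let $\eta=w/\sqrt{w^2+16R^2}$. Integration by parts gives
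$$\int\eta w^2=-\int\eta\,\Phi\cdot L\Phi-\int R\,\nabla R\cdot\nabla\eta .$$
We have $\eta R\le w/4$, $|\nabla R|\le w$, and
$$\nabla\eta=\frac{16(R^2\nabla w-wR\nabla R)}{(w^2+16R^2)^{3/2}}.$$
Hence $-R\,\nabla R\cdot\nabla\eta\le\frac14w|\nabla w|+\eta(1-\eta^2)w^2$. By (11),
$$\int\eta^3w^2\le\frac14\int w\big(|L\Phi|+|\nabla w|\big)\le\frac S2 .$$
Since $1-\eta^2\ge\frac23(1-\eta^3)$, it follows that
$$\int\eta^2R^2=\frac1{16}\int(1-\eta^2)w^2\ge\frac S{48}.\tag{12}$$

**Step 2. Random test functions.** Put $N=\Phi/R$, $a=\log R$ and $G=(N,a):M\to\mathbb R^{l+2}$. The map $G$ is smooth and satisfies the Neumann condition, and $|dG|=w/R\ge4\eta$. Applying $L$ to $\Phi=e^aN$ gives
$$La=\frac{N\cdot L\Phi}R+|dN|^2-|\nabla a|^2,\qquad LN=\frac{(L\Phi)^\perp}R-2\,dN(\nabla a)-|dN|^2N,$$
where $\perp$ denotes the component orthogonal to $N$. The quadratic terms have total squared norm at most $|dG|^4+|dN|^4$. Therefore
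$$R^2|LG|\le R|L\Phi|+\sqrt2\,w^2.\tag{13}$$

Fix $\delta>0$. Let $\xi\in\mathbb R^{l+1}$ and $\zeta\in\mathbb R^{l+2}$ be independent centred Gaussian vectors with covariances $\mathrm{Id}$ and $\frac3{2\delta^2}\mathrm{Id}$. The random function $\psi=(\xi\cdot\Phi)e^{i\zeta\cdot G}$ satisfies
$$\mathbb E\int|\nabla\psi|^2=\Big(1+\frac3{2\delta^2}\Big)S.$$
Its covariance kernel is
$$\mathcal K(x,y)=\Phi(x)\cdot\Phi(y)\,\exp\Big(-\frac{3|G(x)-G(y)|^2}{4\delta^2}\Big).$$
Let $T$ be the covariance operator of $\eta\psi$ on $L^2(\mu)$. Its kernel is $\eta(x)\mathcal K(x,y)\eta(y)$, and $\operatorname{Tr}T\ge S/48$ by (12).

**Step 3. A Hilbert–Schmidt bound.** Fix $x$, and put $\Phi_x=\Phi(x)\cdot\Phi$ and $h=\sqrt{\delta^2+|G-G(x)|^2}$. The chain rule gives
$$Lh\ge\delta^2h^{-3}|dG|^2-|LG|,\qquad|\nabla h|\le|dG|.$$
Use $e^{-3t/2}\le(1+t)^{-3/2}$ and integrate by parts:
$$
\begin{aligned}
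\int\mathcal K(x,\cdot)^2|dG|^2&\le\delta\int\Phi_x^2\,(Lh+|LG|)\\
&\le\delta\int\big(2|\Phi_x||\nabla\Phi_x||dG|+\Phi_x^2|LG|\big).
\end{aligned}
$$
By orthonormality, $\int\Phi_x^2\,d\mu(x)=R^2$ and $\int|\nabla\Phi_x|^2\,d\mu(x)=w^2$. Integrate in $x$, and use $\eta\le\min(1,|dG|/4)$, (13) and (11). We obtain
$$\|T\|_{HS}^2\le\frac\delta{16}\int\big(2w^2+R^2|LG|\big)\le\frac{2+\sqrt2+\sqrt3}{16}\,\delta S\le\frac{\delta S}3 .$$

**Step 4. Counting dimensions.** Let $\Pi$ and $\Pi_\eta$ be the orthogonal projections onto the spans of $\{\phi_i\}_{i<k}$ and $\{\eta\phi_i\}_{i<k}$. Since $\eta\le1$,
$$\operatorname{Tr}T-\operatorname{Tr}(\Pi_\eta T)=\mathbb E\|\eta\psi-\Pi_\eta(\eta\psi)\|^2\le\mathbb E\|\psi-\Pi\psi\|^2\le\Big(1+\frac3{2\delta^2}\Big)\frac S{\lambda_k}.$$
Choose $\delta=S/(1200k)\ge l/(3600k)$. Then $\operatorname{Tr}(\Pi_\eta T)\le\sqrt k\,\|T\|_{HS}\le S/60$, so the left side is at least $S/240$. Hence
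$$\lambda_k\le240\Big(1+\tfrac32(3600k/l)^2\Big)\le5\cdot10^9(k/l)^2.\qquad∎$$

## 6. Proof of Theorem 4

**The lower bound.** We use E. Milman's theorem [M], in the form recalled in [GH, §5.2]. Under $CD(0,\infty)$, if $\mu(B_R)\ge\frac34$ for every $B$ with $\mu(B)\ge\frac12$, then $\lambda_1\ge1/(16R^2)$.

Rescale so that $\lambda_1=1$, and take $R=1/5$. There is then a set $B$ with $\mu(B)\ge\frac12$ and $\mu(B_R)<\frac34$. The function $g=\min(d(\cdot,B),R)$ is 1-Lipschitz and has variance at least $R^2/8$.

Let $f=e^{tL}g$ with $t=R^2/32$. By the Bakry–Émery gradient estimate, $f$ is 1-Lipschitz. The spectral theorem gives
$$\|Lf\|_2\le t^{-1/2},\qquad m:=\int|\nabla f|^2\ge\operatorname{Var}f\ge\operatorname{Var}g-2t\ge R^2/16 .$$
Let $\nu$ be the image of $|\nabla f|^2\mu$ under $f$. It has mass $m$, and $\nu\le f_*\mu$. For a bounded interval $J$, choose $h$ with $h'=\mathbf 1_J$ and $|h|\le|J|$. Then
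$$\nu(J)=-\int h(f)\,Lf\le|J|\,t^{-1/2}.\tag{14}$$

Put $N=\lceil2k/m\rceil$ and $T=2k(N+1)\le Ck^2$. Partition $\mathbb R$ into $T$ intervals of $\nu$-mass $m/T$. Call one of them light if its $f_*\mu$-mass is at most $2/T$. At least $k(N+1)$ intervals are light. For $1\le i<k$, let $J_i$ be the $i(N+1)$-th light interval from the left.

The complement of $\bigcup J_i$ has $k$ components, each containing at least $N$ intervals of the partition. Let $A_1,\dots,A_k$ be their preimages under $f$, with union $A$. Then
$$\mu(A_i)\ge\frac{Nm}T\ge\frac{2(k-1)}T\ge1-\mu(A).$$
Divide each $J_i$ into three intervals of equal $\nu$-mass. By (14), each has length at least $r=m\sqrt t/(3T)\ge c/k^2$. So $d(A_i,A_j)\ge3r$ for $i\ne j$, and $A_r$ misses the preimages of the middle intervals. Therefore
$$1-\mu(A_r)\ge\frac{(k-1)m}{3T}\ge\frac m6\,(1-\mu(A))>0 .$$
Now $MC_k(a)$ forces $\min(ar^2,\sqrt a\,r)\le\log(6/m)$. Hence $a\le Ck^4$.

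**Optimality.** Take $M=[0,k]$ with density $\rho(x)$ proportional to $e^{-x}$. It satisfies $CD(0,\infty)$, and $\lambda_k=\frac14+\pi^2$. Also $\rho(x)\ge\mu([x,k])$.

Let $A_1,\dots,A_k$ and $r$ be as in the definition of $MC_k$. We may assume $y=1-\mu(A)>0$. Order the sets so that $x_i=\inf A_i$ increases with $i$. For $i\ge2$, the intervals $(x_i-r,x_i)$ are disjoint and lie in $A_r\setminus A$. The $i$-th has measure at least
$$r\rho(x_i)\ge r\mu([x_i,k])\ge r(k-i+1)y.$$
Summing over $i$, with $\sqrt a=k(k-1)/2$, gives
$$1-\mu(A_r)\le y(1-\sqrt a\,r)\le ye^{-\sqrt a\,r}.$$
So $MC_k(a)$ holds with $a\ge k^4/16$, while $\lambda_k<11$. ∎

## 7. A remaining question

Theorems 1–3 suggest that $\lambda_k\le\lceil k/l\rceil^2\lambda_l$ for all $k\ge l\ge1$ under $CD(0,\infty)$. We have proved this for $l=1$, for $k=l+1$, and in general up to a universal factor. The exact inequality for all pairs is not proved here.

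## References

[AB] M. S. Ashbaugh, R. D. Benguria, *Optimal bounds for ratios of eigenvalues of one-dimensional Schrödinger operators with Dirichlet boundary conditions and positive potentials*, Comm. Math. Phys. 124 (1989).

[AIM] AIM problem list, *Shape optimization with surface interactions*, as quoted in [TZ].

[BH] J. Bonifacio, K. Hinterbichler, *Unitarization from geometry*, arXiv:1910.04767; *Bootstrap bounds on closed Einstein manifolds*, arXiv:2007.10337.

[F1] K. Funano, *Estimates of eigenvalues of the Laplacian by a reduced number of subsets*, Israel J. Math. 217 (2017).

[F2] K. Funano, *A universal inequality for Neumann eigenvalues of the Laplacian on a convex domain in Euclidean space*, arXiv:2305.04398.

[F3] K. Funano, *A note on the distribution of Neumann eigenvalues of the Laplacian on a Euclidean convex domain*, arXiv:2603.16135.

[FS] K. Funano, T. Shioya, *Concentration, Ricci curvature, and eigenvalues of Laplacian*, Geom. Funct. Anal. 23 (2013).

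[GH] N. Gozlan, R. Herry, *Multiple sets exponential concentration and higher order eigenvalues*, arXiv:1804.06133.

[K] P. Kröger, *Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space*, J. Funct. Anal. 106 (1992).

[L] S. Liu, *An optimal dimension-free upper bound for eigenvalue ratios*, arXiv:1405.2213.

[LOT] J. R. Lee, S. Oveis Gharan, L. Trevisan, *Multiway spectral partitioning and higher-order Cheeger inequalities*, J. ACM 61 (2014).

[M] E. Milman, *On the role of convexity in isoperimetry, spectral gap and concentration*, Invent. Math. 177 (2009); *Isoperimetric bounds on convex manifolds*, Contemp. Math. 545 (2011).

[TZ] Q. Tang, H. Zhang, *Sharp ratios for low-index Neumann eigenvalues on convex domains*, arXiv:2607.05388.
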